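\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\haus}{\mathcal H}
\newcommand{\dist}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\title{Positive Scalar Curvature on Alexandrov Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Gromov's conjecture that the restrictions imposed by positive scalar curvature persist on Alexandrov spaces, where scalar curvature is measured by the volumes of small balls. We prove the torus obstruction and the cube inequality, with a dimensional constant, for all Alexandrov spaces. The scalar curvature bound is needed only almost everywhere. No smoothability, spin or dimension hypothesis is made.
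\end{abstract}

\maketitle

\section{Introduction}

This article concerns a conjecture of Gromov on the scalar curvature of singular spaces. A smooth manifold with uniformly positive scalar curvature contains no large cube, and a closed one has no map of non-zero degree to a torus \cite{SY,GL,G3}. The conjecture predicts that such restrictions survive when smoothness is replaced by a lower curvature bound in the sense of Alexandrov.

Let $X$ be an Alexandrov space of dimension $n\ge2$, that is, a complete geodesic space of that Hausdorff dimension whose curvature is bounded below by a possibly negative constant. Put
\[
v_t(x)=1-\frac{\haus^n(B(x,t))}{\omega_nt^n},\qquad
\Sc(x)=\liminf_{t\to0}\frac{6(n+2)}{t^2}\,v_t(x).
\]
On a Riemannian manifold this is the usual scalar curvature. Gromov conjectured \cite{G1,G2} that the known consequences of $\Sc\ge\sigma$ hold for Alexandrov spaces satisfying this inequality at their regular points. The difficulty is that $X$ need not be a manifold, its singular points may be dense, and it comes with no smooth approximation.

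We settle the two model cases, cubes and tori. Call a continuous map to $\R^k$ with compact zero set \emph{inessential} if it agrees outside a compact set with a continuous map that omits $0$.

\begin{theorem}\label{thm:main}
Let $X$ be an $n$-dimensional Alexandrov space, and let $O\subset X$ be an open set on which $\Sc\ge\sigma>0$ almost everywhere. If $k\in\{n-1,n\}$ and $L\ge10^3n^2/\sqrt\sigma$, then every proper, locally $1$-Lipschitz map $f:O\to B^{\R^k}(0,L)$ is inessential.
\end{theorem}

The case $k=n-1$ expresses the loss of two dimensions at large scales. The space $\mathbb S^2\times\R^{n-2}$ shows that $k$ cannot be lowered further. The case $k=n$ gives the cube inequality.

\begin{corollary}\label{cor:cube}
In the setting of Theorem \ref{thm:main}, suppose that $(\overline O,O)$ is homeomorphic to $([0,1]^n,(0,1)^n)$. Then some pair of opposite faces is at distance at most $2\cdot10^3n^{5/2}/\sqrt\sigma$.
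\end{corollary}

\begin{remark}
The lower curvature bound does not enter the constants, but it cannot be omitted. The $2$-torus carries metrics of curvature $1$ away from a single cone point of angle greater than $2\pi$.
\end{remark}

Our second result is the torus obstruction.

\begin{theorem}\label{thm:torus}
Let $X$ be a compact $n$-dimensional Alexandrov space with $\Sc\ge0$ almost everywhere and $\Sc>0$ on a set of positive measure. Let $N$ be a closed oriented manifold of non-positive sectional curvature and of dimension $k\in\{n-1,n\}$. Then every continuous map $X\to N$ induces the zero map on $H^k(\,\cdot\,;\mathbb Z)$.

In particular, if $M$ is a closed $n$-manifold, then $\mathbb T^n\#M$ has no Alexandrov metric with $\Sc>0$ almost everywhere.
\end{theorem}

Our constants are not sharp, and we do not treat general aspherical targets. In the borderline case we obtain only $\Sc=0$ almost everywhere, so the following is left open.

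\begin{conjecture}
An Alexandrov metric on $\mathbb T^n$ with $\Sc\ge0$ almost everywhere is flat.
\end{conjecture}

Let us compare these statements with earlier work. Li and Mantoulidis \cite{LM} proved obstructions for metrics with cone angles at most $2\pi$ along smooth edges. Burkhardt-Guim \cite{BG} treated continuous metrics on manifolds, with scalar curvature bounds defined through the Ricci flow. Lebedeva and Petrunin \cite{LP} constructed a measure-valued curvature tensor on smoothable Alexandrov spaces. Kapovitch, Lytchak and Petrunin \cite{KLP} studied the deficits $v_t$ on general Alexandrov spaces, chiefly at order $t$. The recent papers \cite{MY,Cur} show that scalar curvature bounds pass to smooth limits under weak notions of convergence. We know of no earlier proof, in any dimension $n\ge3$, that $\mathbb T^n$ has no Alexandrov metric with $\Sc\ge1$.

When there are no singularities of codimension three or more, the method gives more.

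\begin{theorem}\label{thm:dom}
Let $X$ be a compact Alexandrov space without boundary, of dimension $n\ge3$, with $\Sc>0$ almost everywhere. If every tangent cone of $X$ splits off $\R^{n-2}$, then $X$ is homotopy dominated by a closed smooth $n$-manifold of positive scalar curvature.
\end{theorem}

Homotopical restrictions on smooth manifolds, such as the rational inessentiality announced in \cite{OAI}, therefore pass to these spaces.

The guiding idea comes from Wang, Xie, Zhu and Zhu \cite{WXZZ}, who study Ricci limit spaces. They use a splitting $\R^{n-2}\times Y$ to confine the singularities to a surface. They then move a band or a cube to a smooth manifold by a Reifenberg map, and apply a metric inequality there. In their setting the smooth manifolds are given, whereas we have to build them.

Outside a set of codimension three, small balls of $X$ resemble products $\R^{n-2}\times Y$. Where $Y$ is far from flat we smooth it, keeping its curvature non-negative. Elsewhere we construct Euclidean charts whose error is \emph{linear} in the volume deficit. The Liouville measure then shows that the scalar curvature of the glued manifold dominates the deficit as a quadratic form, up to small errors.

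The remaining set is removed by a conformal change with a weight. This device is due to Bi, Hao, He, Shi and Zhu \cite{BHHSZ} and to Brendle and Wang \cite{BW}, who use it for the singularities of minimizing hypersurfaces. We also recall its use by Y. Bi and J. Zhu for metrics that are smooth outside a set of codimension three. We prove the version we need in full.

Section \ref{sec:prelim} contains the local models and a weighted cube inequality for smooth manifolds. Section \ref{sec:proofs} contains the smoothing construction and the proofs of the results above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Alexandrov spaces and their local models}

We use the basic theory from \cite{BGP}, the almost everywhere defined Riemannian structure from \cite{OS}, and Perelman's stability and doubling theorems \cite{Per}. Integrals on $X$ are taken with respect to $\haus^n$. \emph{Bounded geometry} means a lower bound on the injectivity radius together with bounds on all derivatives of the curvature.

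Fix $R=10^3$, $\rho=10^6$ and $\nu>0$. In this subsection $X$ has no boundary, its curvature is at least $-r^2$ with $0\le r\le1$, and the unit balls under consideration have volume at least $\nu$. Constants $C$ depend only on $n$ and $\nu$. The letter $\kappa$ denotes a quantity that tends to $0$ with a small parameter $\delta$. Choose $C_0(n)$ so that $e:=v_\rho+C_0r^2\ge r^2$, and put
\[
a(x)=\int_{B(x,\rho)}e .
\]

\begin{lemma}\label{lem:chart}
For small $\delta$, one can assign to each $x$ with $a(x)\le\delta$ a map $u:B(x,R)\to\R^n$ with the following properties.
\begin{enumerate}
\item The map $u$ is a $(1+\kappa)$-bi-Lipschitz open embedding, and $\int|du\,du^{T}-I|\le Ca(x)$.
\item If $u'$ is assigned to $x'$ and $\dist(x,x')\le100$, there is a rigid motion $A$ such that, on $B(x,R/2)$,
\[
\|u'-Au\|_{W^{1,\infty}}\le\kappa,\qquad\|u'-Au\|_{W^{1,1}}\le Ca(x).
\]
\item If a continuous map $f:B(x,R)\to\R^n$ changes distances by at most $\eps\le1$, then $|u-Af|\le C\eps$ for some rigid motion $A$.
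\end{enumerate}
\end{lemma}

\begin{proof}
Put $b(p,q)=\frac12\dist(p,q)^2$ and
\[
\Theta_{pq}(y)=b(p,y)+b(q,y)-b(p,q)-\langle\log_yp,\log_yq\rangle .
\]
Hinge comparison gives $\Theta\ge-Cr^2$ on $B(x,\rho)$. We first show that
\begin{equation}\label{eq:L1}
\iiint_{B(x,R)^3}|\Theta_{pq}(y)|\,dp\,dq\,dy\le Ca(x).
\end{equation}

We need two consequences of comparison geometry. First, by Bishop--Gromov, the distribution of $\dist(p,\cdot)$ on $[0,\rho]$ differs from the Euclidean one by at most $Ce(p)$ in total variation. Second, let $m_p(z)$ be the midpoint of $p$ and $z$, defined for almost every $z$. The inverse of $m_p$ is $(2+Cr^2)$-Lipschitz, so $(m_p)_*\haus^n\le(2^n+Cr^2)\haus^n$ on $B(p,\rho/2)$. Comparing total masses, we see that $(m_p)_*\haus^n$ differs there from $2^n\haus^n$ by at most $Ce(p)$.

Let $y=m_p(z)$ and $s=2b(y,p)+2b(y,q)$. Comparison for the hinge $zyq$ gives
\[
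b(p,q)+b(z,q)\le s-\Theta_{pq}(y)+Cr^2 .
\]
With $F(t)=(9R^2-t)_+$, it follows that wherever $s<9R^2$,
\[
F\big(b(p,q)+b(z,q)\big)\ge F(s)+|\Theta_{pq}(y)|-Cr^2 .
\]
Fix $q\in B(x,R)$ and integrate over these $(p,z)$. By Bishop's inequality the left side contributes at most $I_0+Cr^2$, where
\[
I_0=\iint_{\R^{2n}}F\big(\tfrac12|v|^2+\tfrac12|v'|^2\big)
=2^n\iint_{\R^{2n}}F\big(|v|^2+|v'|^2\big).
\]
On the right, replacing $dz$ by $2^n\,dy$ costs at most $Ca(x)$. Integrating first in $p$ and then in $y$ gives $2^n\iint F(s)\ge I_0-Ca(x)-Ce(q)$. Hence
\[
\iint_{s<9R^2}|\Theta_{pq}(y)|\,dp\,dy\le Ca(x)+Ce(q),
\]
and integration in $q$ proves \eqref{eq:L1}.

Some point of $B(x,1)$ has $e\le C\delta$. By volume almost rigidity, $B(x,100R)$ is $\kappa$-close to a Euclidean ball, and the spaces of directions in it are $\kappa$-close to $\mathbb S^{n-1}$. For $p,y\in B(x,R)$, the point $y$ is almost the midpoint of $p$ and another point. The usual comparison of angles with comparison angles at strained points \cite[Lemma 5.6]{BGP} therefore gives
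\begin{equation}\label{eq:Linf}
|\Theta_{pq}(y)|\le\kappa\,\dist(y,q)\qquad\text{for }p,q,y\in B(x,R).
\end{equation}

Let $j:B(x,1)\to\R^n$ be a measurable $\kappa$-approximation to the unit ball, with mean zero. Put $\lambda=Mj$, where the matrix $M$ is chosen so that
\[
-\iint b(p,q)\,\lambda(p)\otimes\lambda(q)=I .
\]
For $M=I$ the left side is close to a fixed positive multiple of $I$, so $|M|\le C$. Define $u(y)=\int b(p,y)\lambda(p)\,dp$. If $u'$ and $\lambda'$ belong to $x'$, then almost everywhere
\begin{equation}\label{eq:gram}
du'\,du^T=B-\iint\Theta_{pq}\,\lambda'(p)\otimes\lambda(q),
\qquad B=-\iint b(p,q)\,\lambda'(p)\otimes\lambda(q).
\end{equation}
Taking $u'=u$ gives the integral bound in (1). Applying \eqref{eq:gram} to the three pairs formed from $u$ and $u'$ gives $\|du'-B\,du\|_{L^1}\le Ca(x)$ and $|BB^T-I|\le Ca(x)$.

By \eqref{eq:Linf},
\[
u(z)-u(y)=-\int\langle\log_yp,\log_yz\rangle\lambda(p)\,dp+O(\kappa\,\dist(y,z)).
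\]
Identify the space of directions at $y$ with $\mathbb S^{n-1}$ up to an error $\kappa$. The matrix $A_y=\int\lambda(p)\otimes\log_yp$ and its analogue $A'_y$ then satisfy $A_yA_y^T=I+O(\kappa)$ and $A'_yA_y^T=B+O(\kappa)$, as in \eqref{eq:gram}. Thus $u$ is $(1+\kappa)$-bi-Lipschitz, and $u'-Bu$ is $\kappa$-Lipschitz. The ball is a topological manifold, so $u$ is open. This proves (1), and (2) follows from the Poincar\'e inequality in the chart $u$.

In (3), the definition of $u$ gives $u=\mathrm{const}+M'f+O(\eps)$ with $M'=-\int\lambda\otimes f$. The normalization of $\lambda$ gives $M'M'^T=I+O(\eps)$.
\end{proof}

Next we consider maximal splittings. Let $\mathcal W$ be the class of products $W=\R^{n-2}\times Y$, where $Y$ is a non-negatively curved Alexandrov surface without boundary and all $t$-balls in $W$ have volume at least $\nu t^n$.

\begin{lemma}\label{lem:Z}
Let $O\subset X$ be relatively compact, with $\haus^n(B(x,t))\ge\nu t^n$ for $x\in\overline O$ and $t\le1$. For every $\tau'>0$ there is a compact set $Z\subset\overline O$ with $\dim_{\haus}Z\le n-3$ and the following property. If $K'\subset\overline O\setminus Z$ is compact and $t$ is small, then the $1/\tau'$-ball of $t^{-1}X$ about any point of $K'$ is $\tau'$-close to a ball in a member of $\mathcal W$.

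The set $Z$ is empty if all tangent cones split off $\R^{n-2}$, in particular if $n=2$.
\end{lemma}

\begin{proof}
Let $Z$ consist of the points of $\overline O$ that are not $(n-2,\delta')$-strained. Its dimension is at most $n-3$ by \cite[Theorem 10.6]{BGP}. On $K'$ the strainers can be chosen with lengths bounded below.

If no $\delta'$ had the required property, we would obtain a sequence of rescalings staying away from $\mathcal W$, with $\delta'\to0$ and strainer lengths tending to infinity. A limit is non-negatively curved and splits off $\R^{n-2}$. It satisfies the volume bound by volume convergence, and it has no boundary by the stability theorem. So it belongs to $\mathcal W$, a contradiction.
\end{proof}

In the next lemma $a$ is defined with $r=0$.

\begin{lemma}\label{lem:surface}
One can assign to each $W\in\mathcal W$ a smooth complete Riemannian manifold $(W',g')$ with the same underlying space, so that the following hold.
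\begin{enumerate}
\item The manifolds $W'$ have uniformly bounded geometry and non-negative scalar curvature, and $0\le\dist-\dist'\le10^{-3}$.
\item For each $\tau>0$ there is $\tau'>0$ with this property. A pointed $\tau'$-approximation between $1/\tau'$-balls of $W_1$ and $W_2$ is $\tau$-close, on the concentric $R$-ball, to a smooth map $t$ with $\|t^*g_2'-g_1'\|_{C^5}\le\tau$.
\item If $a(x)\le2\delta$, there is a chart $z$ on $B(x,2R)$ that changes $\dist$ by at most $Ca(x)$, and in which $g'$ is $Ca(x)$-close to the Euclidean metric in $C^5$.
\item For every $x$ we have $a(x)\le C\int_{B(x,C)}\Sc_{g'}\,d\mathrm{vol}_{g'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surface $Y$ is homeomorphic to a plane. Let $\mu\ge0$ be its curvature measure. The Fiala--Hartman inequality
\begin{equation}\label{eq:fiala}
\haus^2(B(y,t))\le\pi t^2-\int_0^t(t-s)\mu(B(y,s))\,ds
\end{equation}
holds on $Y$, since $Y$ is a limit of smooth convex surfaces. In particular $\mu(Y)\le2\pi(1-c_1)$ for some $c_1(n,\nu)>0$. By the theorems of Reshetnyak \cite{Res} and Huber \cite{Hub}, we have $Y=(\mathbb C,e^{2w}|dz|^2)$ with
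\[
w(z)=\mathrm{const}-\frac1{2\pi}\int\log\frac{|z-\zeta|}{\max(1,|\zeta|)}\,d\mu(\zeta).
\]
Isometries between such surfaces are conformal or anticonformal, hence similarities of $\mathbb C$.

Let $\varrho(\zeta)$ be the radius for which the disc $D(\zeta,\varrho(\zeta))$ has area $1$ in $Y$. Fix a smooth radial probability density $\phi$ supported in the unit disc. The function $G=\frac1{2\pi}(\phi*\log|\cdot|-\log|\cdot|)$ is non-negative and supported in that disc. Put
\[
w'(z)=w(z)-\int G\Big(\frac{z-\zeta}{\varrho(\zeta)}\Big)d\mu(\zeta),
\qquad W'=\R^{n-2}\times(\mathbb C,e^{2w'}|dz|^2).
\]
Then $-\Delta w'=\int\varrho^{-2}\phi((z-\zeta)/\varrho)\,d\mu(\zeta)\ge0$. If $Y$ is flat, then $W'=W$. Otherwise $Y$ contains no line, and the splitting is unique. Hence every isometry $W_1\to W_2$ is also an isometry $W_1'\to W_2'$.

Given $y\in Y$, normalize the coordinate so that $y=0$ and $\varrho(0)=1$. By Jensen's inequality, $e^{2(w-\mathrm{const})}$ is uniformly bounded in $L^p_{\rm loc}$ for some $p>1$. Also $w\ge\mathrm{const}-(1-c_1)\log(1+|z|)$. It follows that the constants are bounded, and that the normalized potentials of mass at most $2\pi(1-c_1)$ form a compact family in $L^1_{\rm loc}$.

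On this family the area measure and $\varrho$ vary continuously. So does the distance, locally uniformly, by Reshetnyak's convergence theorem \cite[\S7]{Res}. Thus all the discs $D(\zeta,\varrho(\zeta))$ have diameter at most $C$ in $Y$, and $w\mapsto w'$ is continuous into $C^\infty_{\rm loc}$. Since $y$ was arbitrary, $W'$ has bounded geometry, and
\begin{equation}\label{eq:curvmu}
|\nabla^j\Rm_{g'}|(y)\le C_j\,\mu(B(y,C)).
\end{equation}

As $w'\le w$, we have $\dist'\le\dist$. Consider a short piece of a minimizing $g'$-geodesic in the surface, and normalize at its initial point $y$. On this piece,
\[
w-w'\le\frac1{2\pi}\int_{B(y,C)}\log\frac C{|z-\zeta|}\,d\mu(\zeta).
\]
By Jensen's inequality, $e^{w-w'}$ is bounded by an average of the functions $(C/|z-\zeta|)^{\mu_0/2\pi}$, where $\mu_0=\mu(B(y,C))\le2\pi(1-c_1)$. So the two lengths of the piece differ by at most $C\mu_0$. Summing over pieces of a fixed length gives
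\begin{equation}\label{eq:distmu}
\dist-\dist'\le C\mu(\text{$C$-neighborhood of the geodesic})\le C .
\end{equation}
We now replace the area $1$ in the definition of $\varrho$ by a small constant depending on $n$ and $\nu$. By scaling, the last bound and the radii in \eqref{eq:curvmu} and \eqref{eq:distmu} drop below $10^{-3}$. This proves (1).

Item (2) follows by contradiction from the compactness above, since a limit of the approximations is an isometry for both metrics.

In (3), inequality \eqref{eq:fiala} gives $\mu(B(y,20R))\le Ca(x)$, where $y$ is the projection of $x$. By compactness, the injectivity radius of $W'$ at $x$ exceeds $10R$ for small $\delta$. Normal coordinates have the required properties by \eqref{eq:curvmu} and \eqref{eq:distmu}.

For (4), let $\mu_0=\mu(B(y,T))$ with $T=T(n,\nu)$ large. The smoothing moves curvature only a bounded distance, so it suffices to show that $a(x)\le C\mu_0$. This is clear if $\mu_0\ge1/T$. Otherwise compactness shows that the injectivity radius of $W'$ at $x$ exceeds $10\rho$. Then \eqref{eq:curvmu}, \eqref{eq:distmu} and $\haus^n\ge\mathrm{vol}_{g'}$ give $e\le C\mu_0$ on $B(x,\rho)$.
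\end{proof}

The models will be assembled by a Reifenberg construction, as in \cite[Appendix 1]{CC} and \cite{FIKLN}. We need to keep track of the error locally.

Let $\{x_i\}$ be a finite part of a maximal $1$-separated subset of $X$. Call $i$ \emph{interior} if all points of that subset within distance $500$ of $x_i$ belong to the family. For numbers $\eps_i\ge0$, write $\eps_i^*$ for the sum of the $\eps_j$ with $\dist(x_i,x_j)\le C$.

\begin{lemma}\label{lem:glue}
Let $(N_i,g_i,o_i)$ be complete $n$-manifolds of uniformly bounded geometry, and let $f_i:B(x_i,R)\to B(o_i,R)$ be pointed $10^{-2}$-approximations. Whenever $\dist(x_i,x_j)\le100$, let $t_{ij}:B(o_j,300)\to N_i$ be smooth, with $t_{jj}=\mathrm{id}$ and $\dist(t_{ij}f_j,f_i)\le10^{-2}$. Assume that, whenever the maps are defined,
\[
\|t_{ij}^*g_i-g_j\|_{C^5}\le\eps_j,\qquad
\sup_{B(o_j,100)}\dist(t_{li}t_{ij},t_{lj})\le\eps_j .
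\]
If all $\eps_j$ are small, there is a Riemannian manifold $(\Sigma,g)$ covered by open embeddings $T_i:B(o_i,10)\to\Sigma$, for $i$ interior, such that
\[
\|T_i^*g-g_i\|_{C^2}\le C\eps_i^* .
\]
The images of $T_i$ and $T_j$ are disjoint if $\dist(x_i,x_j)>100$. Otherwise $T_i^{-1}T_j$ agrees with $t_{ij}$ up to $C\eps_i^*$, both in its domain and in $C^2$.
\end{lemma}

\begin{proof}
Using cut-off normal coordinates, choose maps $E_i:N_i\to\R^m$ that are supported in $B(o_i,20)$ and have uniformly bounded derivatives. Require that for $y\in B(o_i,15)$ and all $y'$,
\[
|E_i(y)|\ge C^{-1},\qquad|E_i(y)-E_i(y')|\ge C^{-1}\min(\dist(y,y'),1).
\]
Let the first component of $E_i$ equal $1$ on $B(o_i,3)$ and vanish outside $B(o_i,4)$.

On $B(o_j,15)$ define $F_j=(E_it_{ij})_i$, with zero entries for distant $i$. This is an embedding with uniform bounds, onto a submanifold $P_j$ of a Euclidean space. The maps $t_{ij}$ have covariant Hessian $O(\eps_j)$ in $C^4$. By interpolation, the approximate cocycle identity therefore holds in $C^5$. Hence $F_it_{ij}-F_j=O(\eps_j^*)$ in $C^5$ on overlaps. The nearest point projections $\Pi_i$ to $P_i$ then agree up to $O(\eps_j^*)$ in $C^4$, on tubes of a fixed small radius.

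Consider the union of these tubes about the sets $F_j(B(o_j,3))$. Cutting off the first components of the $E_i$ and normalizing gives a partition of unity $\chi_i$ on it, with bounded derivatives. Put $\Pi=\sum\chi_i\Pi_i$. Let $Q(y)$ be the spectral projection of $d\Pi(y)$ for the eigenvalues near $0$, and consider the equation
\[
Q(y)(y-\Pi(y))=0 .
\]
With $\Pi_j$ in place of $\Pi$, this equation cuts out $P_j$ transversally. By the implicit function theorem, its solution set is locally a normal graph over $P_j$, of $C^3$ norm $O(\eps_j^*)$. None of these estimates depends on the ambient dimension.

Let $T_j(y)$ be the point of the graph over $F_j(y)$. Take for $\Sigma$ the union of the images for interior $j$, and set $g=\sum\chi_i(T_i)_*g_i$. The assertions follow from the graph estimate and the lower bounds for $E_i$.
\end{proof}

\subsection{A weighted cube inequality}

Suppose that $H$ is a homotopy with compact zero set from $h$ to a nowhere vanishing map. Then $x\mapsto H(x,\chi(x))$, for a suitable compactly supported cut-off $\chi$, shows that $h$ is inessential. So inessentiality is invariant under homotopies with compact zero set. It is preserved by precomposition with proper maps, and it may be checked on an open neighborhood of the zero set.

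For a metric $g$ in dimension $d$ and a smooth function $\psi$, put
\[
S_m(g,\psi)=\Sc_g-2\Delta\psi-\Big(1-\frac1m\Big)|\nabla\psi|^2 .
\]
The change $\tilde g=e^{2\omega}g$, $\tilde\psi=\psi-(d-2)\omega$ preserves $\int|\nabla\ph|^2e^\psi$ and multiplies the measure $e^\psi d\mathrm{vol}$ by $e^{2\omega}$. Direct computation gives
\begin{equation}\label{eq:conf}
e^{2\omega}S_m(\tilde g,\tilde\psi)=S_m(g,\psi)-2\Delta\omega
-\frac{2(d-2)}m\langle\nabla\psi,\nabla\omega\rangle
-\frac{(d-2)(m-d+2)}m|\nabla\omega|^2 .
\end{equation}

\begin{lemma}\label{lem:absorb}
Let $m>0$ and $0<\gamma\le1$, and let $Q$ be smooth. Suppose that
\[
\int\big(2\gamma|\nabla\ph|^2+(S_{m+\gamma}(g,\psi)-Q)\ph^2\big)e^\psi\ge0
\]
for all compactly supported $\ph$. Then $S_m(g,\psi')\ge Q$ for some smooth $\psi'$.
\end{lemma}

\begin{proof}
The associated operator has a positive supersolution $e^l$ on each component \cite{FCS}. For $\psi'=\psi+\gamma l$ we find
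\[
S_m(g,\psi')-Q\ge(2\gamma-\gamma^2)|\nabla l|^2+\frac{|\nabla\psi'|^2}m-\frac{|\nabla\psi|^2}{m+\gamma}.
\]
This is non-negative by the Cauchy--Schwarz inequality.
\end{proof}

The next theorem is a form of Gromov's $\mu$-bubble descent \cite{G3}, with singularities treated as in \cite{BHHSZ,BW}.

\begin{theorem}\label{thm:descent}
Let $0<\beta\le1$ and $c=\beta/(1+\beta)$. Let $(N,g)$ be a smooth $d$-manifold without boundary, possibly incomplete, and let $k\in\{d-1,d\}$ with $k\ge0$. Let $\psi$, $\eta$ and $h:N\to\R^k$ be smooth, where $\eta\ge0$ has compact support. If
\begin{equation}\label{eq:adm}
\eta^2S_{d+\beta}(g,\psi)+c|h|^2>2\sum_{j=1}^k|\eta\nabla h_j-h_j\nabla\eta|\quad\text{on }N,
\end{equation}
then $h$ is inessential.
\end{theorem}

\begin{proof}
The zeros of $h$ lie in $\operatorname{supp}\eta$. We use induction on $k$. If $k=0$, we must show that $N$ is empty. Here $N$ is compact, $d\le1$ and $S_{d+\beta}>0$. This is impossible on a point, and also on a circle by integration. Now let $k\ge1$, and write $h=(h_1,\hat h)$ and $m=d+\beta$.

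\emph{The hypersurface.} Choose a cut-off $\chi$ equal to $1$ near $\operatorname{supp}\eta$, an open set $N_0\supset\operatorname{supp}\chi$, and a compact smooth domain $N_1$ whose interior contains $\overline{N_0}$. On the compact set $\Gamma=\overline{N_0}\setminus\operatorname{int}\{\chi=1\}$ we have $|h|\ge2d_0>0$. For small $t>0$ put $\mu=h_1/(\eta+t)$, and let $\Omega\subset N_1$ minimize
\[
\int_{\partial^*\Omega\cap\operatorname{int}N_1}e^\psi-\int_\Omega\mu e^\psi .
\]
Then $M=\partial\Omega\cap N_0$ is smooth outside a closed set of Hausdorff dimension at most $d-8$ \cite{Sim}.

If $x\in\Gamma$ and $h_1(x)\ge d_0$, then $\mu\ge d_0/2t$ on a ball $B$ of fixed small radius about $x$. Adding $B$ to $\Omega$ raises the perimeter term by at most a fixed multiple of $\mathrm{vol}(B\setminus\Omega)$, by the divergence theorem for the radial field. So for small $t$ the point $x$ is interior to $\Omega$. Likewise, $x$ is exterior if $h_1(x)\le-d_0$. In particular, $|\hat h|\ge d_0$ on $M\cap\Gamma$.

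Let $h_1'$ be continuous, zero on $M$, positive inside $\Omega$ and negative outside. The linear homotopy from $h$ to $(h_1',\hat h)$ has no zero on $\Gamma\cap N_0$. By Tietze's theorem, it now suffices to prove that $\hat h|_M$ is inessential.

On the regular part of $M$, the mean curvature is $H=\mu-\partial_{\mathbf n}\psi$, where $\mathbf n$ is the outer normal. Let $\mathrm{II}$ be the second fundamental form. The second variation and the Gauss equation give
\[
\int_M\big(2|\nabla\ph|^2+S^M_m\ph^2\big)e^\psi\ge
\int_M\Big(S^N_m+\mu^2+|\mathrm{II}|^2-\frac{(\mu-H)^2}m-2|\nabla\mu|\Big)\ph^2e^\psi .
\]
Since $(\mu-H)^2/m\le|\mathrm{II}|^2+\mu^2/(1+\beta)$, the last bracket is at least
\[
Q=S^N_m+c\mu^2-2|\nabla\mu| .
\]
Put $\eta'=\eta+t\chi$ and $E=2\sum_{j\ge2}|\eta'\nabla h_j-h_j\nabla\eta'|$. For small $t$ there is $m_0>0$ with
\begin{equation}\label{eq:margin}
\eta'^2Q+c|\hat h|^2-E\ge m_0\quad\text{on }M.
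\end{equation}
Off $\Gamma$ this follows from \eqref{eq:adm}, which remains true on $N_1$ with $\eta+t$ in place of $\eta$. On $\Gamma$ the left side is at least $cd_0^2-O(t)$.

Fix such a $t$, and replace $Q$ by a slightly smaller smooth function. If $M$ is smooth, Lemma \ref{lem:absorb} with $\gamma=1$ and the induction hypothesis finish the proof.

\emph{The singular set.} Otherwise let $Z$ be the singular set of $\partial\Omega$ in $\overline{N_0}$, and let $d'=d-1\ge7$. Since $\dim_{\haus}Z<k-1$, we may add a small constant to $\hat h$ so that $|\hat h|\ge d_1>0$ on a neighborhood $V$ of $Z$. Let $A$ and $\Lambda$ be large. Cover $Z$ by finitely many ambient balls $B(p_i,s_i)$, centered on $Z$, with $\sum s_i^{d'-5}$ very small. Put
\[
\Psi=A\sum_is_i^{d'-5}\varrho_i^{3-d'},\qquad w=e^\omega=(1+\Psi)^{1/2}.
\]
Here $\varrho_i$ is the ambient distance from $p_i$, smoothly truncated at a fixed radius.

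Since $H$ is bounded, $-\Delta_M\varrho_i^{3-d'}\ge\varrho_i^{1-d'}$ near $p_i$. Apply \eqref{eq:conf} on $M\setminus Z$. The coefficient $(d'-2)(3+\beta)/m$ is less than $4$, so
\[
w^2\tilde S_m\ge S_m^M+P,\qquad P=\frac{\Lambda\Psi-\eps}{1+\Psi}.
\]
Given $A$ and $\Lambda$, the cover can be chosen so that $\eps>0$ is as small as we wish and $\Psi\le\eps$ outside $V$. Lemma \ref{lem:absorb} provides $\psi'$ with $S_{d'+\beta}(w^2g,\psi')\ge(Q+P)/w^2$.

On $B(p_i,2s_i)$ we have $w\ge C^{-1}\sqrt A/s_i$. Hence there is a smooth cut-off $\xi$ that vanishes near $Z$, equals $1$ outside these balls, and satisfies $|\nabla\xi|\le CA^{-1/2}w$. Put $\tau=\xi/w\in[0,1]$. Condition \eqref{eq:adm} for $(w^2g,\psi',\xi\eta',\hat h)$ follows once
\[
F:=\tau^2\eta'^2(Q+P)+c|\hat h|^2-\tau E
\]
has a positive lower bound independent of $A$, because the term containing $\nabla\xi$ is $O(A^{-1/2})$.

By \eqref{eq:margin}, there is a fixed $\eps_1>0$ such that $F\ge m_0/2$ where $\Psi\le\eps_1$. The remaining points lie in $V$, and there $P$ is as large as we wish. At those points \eqref{eq:margin} gives
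\[
F\ge\min(m_0,cd_1^2)-\tau\eta'^2|Q|+\tau^2\eta'^2P
\ge\min(m_0,cd_1^2)-\frac{\eta'^2Q^2}{4P}.
\]
This is the required bound. By induction, $\hat h$ is inessential on $M\setminus Z$, and hence on $M$.
\end{proof}

\section{Proofs of Main Theorems}\label{sec:proofs}

We first transfer the scalar curvature bound to a smooth manifold. The function $\omega$ in the statement will later serve to remove $Z$.

\begin{proposition}\label{prop:smooth}
Let $X$ have no boundary, and let $O\subset X$ be open and relatively compact. Let $s$ be bounded and measurable, with $s\le\Sc$ almost everywhere on $O$, and let $\gamma,\theta>0$. Then there is a set $Z$ as in Lemma \ref{lem:Z} with the following property.

For each compact $K\subset O\setminus Z$ and all small $r$, there are a Riemannian $n$-manifold $\Sigma_r$, an open set $O_r$ with $K\subset O_r\subset O$, a proper continuous map $\Phi:O_r\to\Sigma_r$, and a measurable map $\pi:\Sigma_r\to B(K,Cr)$ such that:
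\begin{enumerate}
\item The set $\pi^{-1}(K)$ is relatively compact, $\dist(\pi\Phi x,x)\le Cr$, and $\dist(\pi y,\pi y')\le2r$ whenever $\dist(y,y')\le r$.
\item Let $\omega$ be Lipschitz, $P$ continuous and $b\in\R$. Suppose that
\begin{equation}\label{eq:formX}
\int_X\gamma|\nabla\ph|^2+4\ph\langle\nabla\ph,\nabla\omega\rangle+(s-b|\nabla\omega|^2-P)\ph^2\ge0
\end{equation}
for all Lipschitz $\ph$ compactly supported in $O$. Then there are smooth functions $\omega_r$ with $\sup|\omega_r-\omega\circ\pi|\to0$ such that, for small $r$ and all $\ph\in C_c^\infty(\Sigma_r)$,
\begin{equation}\label{eq:formS}
\int_{\Sigma_r}2\gamma|\nabla\ph|^2+(\Sc_{\Sigma_r}-2\Delta\omega_r-b|\nabla\omega_r|^2-P\circ\pi+\theta)\ph^2\ge0 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that the curvature is at least $-1$. Take $\nu$ as in Lemma \ref{lem:Z}. We choose in turn a small $\delta$, a large $\ell$, a much smaller $\tau$, and a still smaller $\tau'$, which determines $Z$. None of these choices depends on $K$ or $r$. In Steps 1--4 we work in $r^{-1}X$, on a fixed compact neighborhood of $K$ in $O\setminus Z$. The edge of this neighborhood recedes to infinity as $r\to0$ and plays no role.

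\emph{Step 1: the manifold.} Take a maximal $1$-separated set $\{x_i\}$. Put
\[
E=\{x_i:a(x_i)>\delta\},\qquad
\eps_i=a(x_i)+\tau\mathbf 1_{\{\dist(x_i,E)\le4\ell\}} .
\]
For $x_i\notin E$, let $u_i$ be the chart of Lemma \ref{lem:chart}.

If $\dist(x_i,E)>3\ell$, use the \emph{flat model} $N_i=\R^n$, with $f_i=u_i$ and $z_i=\mathrm{id}$. Otherwise use the \emph{product model} $N_i=W_i'$, where $W_i$ and the approximation $f_i$ come from Lemma \ref{lem:Z}. We may take $f_i$ continuous. By volume convergence, the values of $a$ at corresponding points of $X$ and $W_i$ differ by at most $\tau$.

For a product model with $x_i\notin E$, let $z_i$ be the chart of Lemma \ref{lem:surface}(3). By Lemma \ref{lem:chart}(3), we can compose it with a rigid motion so that $|z_if_i-u_i|\le C\eps_i$.

Between two product models, take $t_{ij}$ from Lemma \ref{lem:surface}(2). In all other cases take $t_{ij}=z_i^{-1}A_{ij}z_j$, with $A_{ij}$ from Lemma \ref{lem:chart}(2). When only product models are involved, the errors in Lemma \ref{lem:glue} are at most $C\tau$.

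Now consider indices at distance greater than $C$ from $E$. Every $z_it_{ij}z_j^{-1}$ is within $C\eps_i^*$ of $A_{ij}$. The $L^1$ bounds for $u_i-A_{ij}u_j$ show that the rigid motions $A_{ij}$ form a cocycle up to $C\eps_i^*$. So here the errors are at most $C\eps_i^*\le\kappa$. Lemma \ref{lem:glue} therefore gives a manifold $(\Sigma,g)$ of bounded geometry.

\emph{Step 2: the maps.} Put $\hat f_i=z_i^{-1}u_i$ if $\dist(x_i,E)\ge\ell/5$, and $\hat f_i=f_i$ otherwise. Let $\varpi_i$ be a $C$-Lipschitz partition of unity subordinate to the balls $B(x_i,2)$. Define $\Phi(x)$ as the nearest point projection to $\Sigma$ of $\sum\varpi_i(x)T_i\hat f_i(x)$, in the Euclidean space used to prove Lemma \ref{lem:glue}.

For $y\in T_i(B(o_i,2))$, let $\pi(y)$ be a point whose image under $f_i$ is $2\cdot10^{-2}$-close to $T_i^{-1}y$. Let $\Sigma_r$ be the union of the sets $T_i(B(o_i,3))$ with $\dist(x_i,K)\le10$, and put $O_r=\Phi^{-1}(\Sigma_r)$. Properness and (1) follow from Lemma \ref{lem:glue}.

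Let $U=\{\dist(\cdot,E)>\ell/4\}$. In the charts $u_i$ and $z_iT_i^{-1}$, the map $\Phi|_U$ differs from the identity by at most $\kappa$ in $W^{1,\infty}$ and by at most $C\eps_i^*$ in $W^{1,1}$. It is therefore an open embedding, which is locally $(1+\kappa)$-bi-Lipschitz. Identify $U$ with its image, and write the metric tensor of $X$ as $g+q$. On $U$, the function $H=|q|+|\Rm_g|$ satisfies
\begin{equation}\label{eq:H}
H\le\kappa,\qquad\int_{B(x_i,2)}H\le C\eps_i^* .
\end{equation}

\emph{Step 3: comparison of volumes.} Fix $\ph\in C_c^\infty(\Sigma_r)$, and let $\ph_i$ be its mean on $T_i(B(o_i,1))$. Put
\[
I=\int_\Sigma|\nabla\ph|^2,\qquad J=\sum_i\eps_i\ph_i^2 .
\]
Let $B_i$ denote a ball of radius $C$ about $\Phi(x_i)$. For $0\le F\le C$, the Poincar\'e inequality gives
\begin{equation}\label{eq:poinc}
\frac12\ph_i^2\int_{B_i}F-C\int_{2B_i}|\nabla\ph|^2\le\int_{B_i}F\ph^2
\le2\ph_i^2\int_{B_i}F+C\int_{2B_i}|\nabla\ph|^2 .
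\end{equation}
In particular, $\int_UH\ph^2\le C(I+J)$.

Choose a smooth non-increasing function $\vartheta$, constant on $[0,\rho]$ and zero on $[2\rho,\infty)$, with $\int_{\R^n}\vartheta(|v|)\,dv=1$. Put
\[
c_0=\frac1{6n}\int_{\R^n}\vartheta(|v|)|v|^2dv,\qquad
D(x)=1-\int_X\vartheta(\dist(x,\cdot))=-\int\vartheta'(t)\,\omega_nt^nv_t(x)\,dt .
\]
By Bishop--Gromov, $e\le D+Cr^2$. Let $\chi$ be a $C/\ell$-Lipschitz cut-off on $\Sigma$ that is supported where $\dist(\cdot,E)\ge\ell$ and equals $1$ where $\dist(\cdot,E)\ge2\ell$. We claim that
\begin{equation}\label{eq:flatpart}
c_0\int\chi\,\Sc_g\,\ph^2\ge\int\chi D\ph^2-C(\sqrt\kappa+\ell^{-1})(I+J).
\end{equation}

Let $y\in\operatorname{supp}\chi$. By \eqref{eq:H}, the volume lower bound and \cite{CGT}, the injectivity radius of $\Sigma$ at $y$ exceeds $3\rho$. Write $y_t=\exp_y(tv)$ for $|v|<3\rho$. The Jacobi equation shows that the Jacobian of $\exp_y$ at $v$ is
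\[
1-\int_0^1t(1-t)\Ric(\dot y_t,\dot y_t)\,dt+O\Big(\kappa\int_0^1H(y_t)\,dt\Big).
\]
The density of $\haus^n$ with respect to $\mathrm{vol}_g$ is $1+\frac12\operatorname{tr}q+O(\kappa H)$. For almost every $(y,v)$, measuring the curve $y_t$ in $X$ gives
\[
\dist_X(y,y_1)\le|v|+\frac1{2|v|}\int_0^1q(\dot y_t,\dot y_t)\,dt .
\]
Since $\vartheta$ is non-increasing, we obtain
\begin{align*}
D(y)\le\int_{|v|<3\rho}\int_0^1\Big[&\vartheta(|v|)\,t(1-t)\Ric(\dot y_t,\dot y_t)
-\frac{\vartheta(|v|)}2\operatorname{tr}q(y_1)\\
&-\frac{\vartheta'(|v|)}{2|v|}q(\dot y_t,\dot y_t)+C\kappa\big(H(y_t)+H(y_1)\big)\Big]dt\,dv .
\end{align*}

Multiply by $\zeta=\chi\ph^2$ and integrate over $\Sigma$. The geodesic flow preserves the Liouville measure. In each term we may therefore move the base point to the place where the tensor is evaluated. This replaces $\zeta(y)$ by $\zeta(y_{-t})$ or $\zeta(y_{-1})$.

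If we put $\zeta(y)$ back, the Ricci term becomes $c_0\int\Sc_g\,\zeta$. The two terms in $q$ then cancel, because $\int\vartheta'(|v|)|v|\,dv=-n$. To estimate the cost of this replacement, use
\[
|\zeta(y_{-t})-\zeta(y)|\le C\ell^{-1}\ph(y)^2+2|\ph(y)|\,|\ph(y_{-t})-\ph(y)|+|\ph(y_{-t})-\ph(y)|^2 .
\]
Liouville invariance also gives $\iint|\ph(y_{-t})-\ph(y)|^2dv\,dy\le CI$. Since $H\le\kappa$, the total error is at most $C(\sqrt\kappa+\ell^{-1})(\int_UH\ph^2+I)$. This proves \eqref{eq:flatpart}.

\emph{Step 4: the neighborhood of $E$.} Put
\[
A=\int(1-\chi)\Sc_g^+\ph^2,\qquad B=\int\chi e\ph^2,\qquad
N=\sum_{\dist(x_i,E)\le4\ell}\ph_i^2 .
\]
Only product models occur near $\operatorname{supp}(1-\chi)$, so $\Sc_g\ge-C\tau$ there. Hence
\begin{equation}\label{eq:edgepart}
\int(1-\chi)\Sc_g\,\ph^2\ge A-C\tau(N+I).
\end{equation}

For large $\ell$, each ball $B_i$ satisfies either $\chi\ge1/3$ throughout or $1-\chi\ge1/3$ throughout. In the first case $a(x_i)\le C\int_{B_i}\chi e$. In the second case, items (2) and (4) of Lemma \ref{lem:surface} give $a(x_i)\le C\int_{B_i}(1-\chi)\Sc_g^++C\tau$. By \eqref{eq:poinc},
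\[
J\le C(A+B+I)+C\tau N .
\]
Since $\eps_i>\delta$ on $E$, the Poincar\'e inequality on balls of radius $10\ell$ gives $N\le C(\ell,\delta)(I+J)$. Taking $\tau$ small, we conclude that $\tau N\le(I+J)/\ell$ and $J\le C(A+B+I)$.

Now add $c_0$ times \eqref{eq:edgepart} to \eqref{eq:flatpart}. The error involving $A$ is absorbed, and the error involving $B$ is controlled by $e\le D+Cr^2$. Return to the original scale. For any prescribed $\theta'\in(0,1)$, suitable parameters give
\begin{equation}\label{eq:V}
\int_\Sigma\theta'|\nabla\ph|^2+\Sc_g\,\ph^2\ge\int_\Sigma V_r\ph^2,
\qquad V_r=\chi\Big(\frac{(1-\theta')D}{c_0r^2}-\theta'\Big)\ge-C .
\end{equation}
We require $\theta'\le\gamma$ and $\theta'(1+\sup|s|)\le\theta/2$.

\emph{Step 5: the limit $r\to0$.} Let $G_r$ be the part of our neighborhood of $K$ at distance greater than $3\ell r$ from $E$. At a regular point $x$, volume convergence gives $\sup_{B(x,Tr)}e\to0$ for every fixed $T$. Consequently $\haus^n(B(E,5\ell r))\to0$, and $q\to0$ in measure by \eqref{eq:H}. By the definitions of $\Sc$ and $c_0$, we have $\liminf V_r\ge s-\theta/2$ almost everywhere.

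The function $\omega|_{G_r}$ has a uniformly Lipschitz extension to $\Sigma$ that stays within $O(r)$ of $\omega\circ\pi$. Let $\omega_r$ be a sufficiently fine smoothing of this extension.

Suppose that \eqref{eq:formS} fails along a sequence $r\to0$, for functions $\ph_r$ with $\int\ph_r^2=1$. By \eqref{eq:V},
\begin{equation}\label{eq:contra}
\int_\Sigma\gamma|\nabla\ph_r|^2+4\ph_r\langle\nabla\ph_r,\nabla\omega_r\rangle
+(V_r-b|\nabla\omega_r|^2-P\circ\pi)\ph_r^2<-\theta .
\end{equation}
So the energies of the $\ph_r$ are bounded. Define $\hat\ph_r$ on $X$ by patching, with the $\varpi_i$, the function $\ph_r\circ\Phi$ when $\dist(x_i,E)>\ell r$ and the constant $(\ph_r)_i$ otherwise. These functions are bounded in $W^{1,2}(X)$ and agree with $\ph_r$ on $G_r$. A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$ to some $\ph$ compactly supported in $O$ \cite{KMS}. By the Poincar\'e inequality,
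\[
\int_{\Sigma\setminus G_r}\ph_r^2\le C\int_{B(E,5\ell r)}\hat\ph_r^2+O(r^2)\longrightarrow0 .
\]
Thus the region outside $G_r$ contributes at least $-o(1)$ to \eqref{eq:contra}. On $G_r$, use lower semicontinuity for the energy and Fatou's lemma for $V_r$; the other terms converge. The left side of \eqref{eq:formX} is then at most $-\theta/2$ for $\ph$. This is a contradiction, since Lipschitz functions are dense in $W^{1,2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use only the following weaker hypothesis: there is a bounded measurable $s\le\Sc$ such that
\begin{equation}\label{eq:spectral}
\int\tfrac1n|\nabla\ph|^2+s\ph^2\ge\sigma\int\ph^2
\end{equation}
for all Lipschitz $\ph$ compactly supported in $O$.

Passing to the double, we may assume that $X$ has no boundary. Rescale so that $L=10$ and $\sigma\ge10^4n^4$, and replace $O$ by $\{|f|<9\}$. Put $\beta=\gamma=1/n$, so that $c=1/(n+1)$. Let $Z$ be given by Proposition \ref{prop:smooth} with $\theta=\sigma/4$.

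Since $\dim_{\haus}Z<k$, there is $y_0\notin f(Z)$ with $|y_0|<1$. It suffices to prove that $h=f-y_0$ is inessential. Choose a neighborhood $V$ of $Z$ on which $|h|\ge2d_0>0$.

\emph{The conformal factor.} If $Z$ is empty, take $\omega=P=0$. Otherwise $n\ge3$. For $d=n$ and $m=n+2/n$, the last coefficient in \eqref{eq:conf} is
\[
b=\frac{(n-2)(2+2/n)}{n+2/n}<2 .
\]
Put $\alpha=2/b>1$, and choose $\iota>0$ so that $p:=n-2-2\iota-1/\alpha>n-3$. Let $A$ and $\Lambda$ be large. Cover $Z$ by finitely many balls $B(z_i,t_i)$, centered on $Z$, with $\sum t_i^p$ very small.

The heat kernel $\mathsf H_t$ of $X$ is locally Lipschitz and satisfies two-sided Gaussian bounds \cite{KMS,GKO,JLZ}. Put
\[
U_i=\int_{t_i^2}^1t^\iota\,\mathsf H_t(z_i,\cdot)\,dt,\qquad
\Psi=A\sum_it_i^pU_i,\qquad\omega=\alpha\log(1+\Psi).
\]
Integration by parts in $t$ gives, on $O$,
\[
-\Delta U_i\ge\iota\int_{t_i^2}^1t^{\iota-1}\mathsf H_t\,dt-\mathsf H_1\ge\Lambda U_i-C_\Lambda .
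\]
The $U_i$ are uniformly bounded outside $V$. So, for any $\eps>0$, a suitable cover gives $\Psi\le\eps$ outside $V$ and, in the weak sense,
\[
-2\Delta\omega-b|\nabla\omega|^2=-2\alpha\frac{\Delta\Psi}{1+\Psi}
\ge P:=2\alpha\frac{\Lambda\Psi-\eps}{1+\Psi}.
\]
We arrange that $P\ge-\sigma/8$. The Gaussian lower bound gives $e^\omega\ge C^{-1}A^\alpha/t_i$ on $B(z_i,3t_i)$.

Apply Proposition \ref{prop:smooth} to $K=\{|f|\le6\}\setminus\bigcup B(z_i,t_i/2)$. By \eqref{eq:spectral}, condition \eqref{eq:formX} holds with $\sigma+P$ in place of $P$. Write $w=e^{\omega_r}$. For small $r$, formulas \eqref{eq:formS} and \eqref{eq:conf} together with Lemma \ref{lem:absorb} give a smooth $\psi'$ on $\Sigma_r$ with
\[
w^2S_{n+\beta}(w^2g,\psi')\ge\sigma/2+P\circ\pi .
\]

\emph{Moving the map to $\Sigma_r$.} By Proposition \ref{prop:smooth}(1), inf-convolution and smoothing turn a locally $1$-Lipschitz function $F$ on $O$ into a smooth $3$-Lipschitz function within $O(r)$ of $F\circ\pi$. Applying this to the components of $h$ gives a map $h_r$.

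Applying it to the distances from the $z_i$, we obtain a smooth cut-off $\xi$. It vanishes over the balls $B(z_i,t_i)$, equals $1$ over the complement of the balls $B(z_i,3t_i)$, and satisfies $|\nabla\xi|\le CA^{-\alpha}w$. Let
\[
\eta=\eta_0\,\zeta(|h_r|)\,\xi,\qquad\eta_0=\frac c{100n^2},
\]
where $\zeta$ is a cut-off with $\zeta=1$ on $[0,1]$, $\zeta=0$ on $[3,\infty)$ and $|\zeta'|\le1$. The function $\eta$ vanishes outside $\pi^{-1}(K)$, so it has compact support.

We verify \eqref{eq:adm} for $(w^2g,\psi',\eta,h_r)$. We have $w\ge1/2$ everywhere. Also $\xi=1$ where $w<2$, and $|h_r|\ge d_0$ where $w\ge2$. For large $A$, the terms containing $\nabla\eta$ therefore add up to at most $\frac c2|h_r|^2$. With $\tau=\eta/w\le2\eta_0$, it remains to show that
\[
\tau^2(\sigma/2+P\circ\pi)+\tfrac c2|h_r|^2>6n\tau .
\]
There are three cases.
\begin{itemize}
\item If $|h_r|\ge1$, the inequality follows from $12n\eta_0<c/2$.
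\item If $|h_r|<1$ and $w<2$, then $\tau\ge\eta_0/2$. The inequality follows from $\sigma\ge10^4n^4>48n/\eta_0$.
\item If $w\ge2$, then $|h_r|\ge d_0$ and $P\circ\pi$ is at least a fixed multiple of $\Lambda$. For large $\Lambda$, the arithmetic--geometric mean inequality applies.
\end{itemize}

By Theorem \ref{thm:descent}, $h_r$ is inessential. Hence so is $h_r\circ\Phi$ on $O_r$. For small $r$, the zeros of the linear homotopy from $h_r\circ\Phi$ to $h$ lie in $K$. Thus $h$ is inessential on $O_r$, which contains its zero set, and so on $O$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cube}]
Suppose that each pair of opposite faces $\partial_j^\pm$ is at distance greater than $2T$, where $T=10^3n^{5/2}/\sqrt\sigma$. Put
\[
f_j=n^{-1/2}\big(\min(\dist(\cdot,\partial_j^-),2T)-T\big).
\]
The map $f=(f_1,\dots,f_n)$ is $1$-Lipschitz, and its restriction to $O$ is proper over $B(0,T/\sqrt n)$. By Theorem \ref{thm:main}, its boundary values extend to a map of the cube without zeros. This contradicts the Poincar\'e--Miranda theorem.
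\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Put $s=\min(\Sc,1)$. The Poincar\'e inequality gives \eqref{eq:spectral} on $X$ for some $\sigma>0$. The same inequality holds on every covering of $X$, as one sees by testing with the square root of the fiberwise sum of $\ph^2$.

We may assume that $f:X\to N$ is Lipschitz. Let $\hat X\to X$ be the pull-back of the universal cover $\tilde N$. Compose the lift of $f$ with the inverse of an exponential map of $\tilde N$. This gives a proper Lipschitz map $F:\hat X\to\R^k$. After rescaling the target, the proof of Theorem \ref{thm:main}, applied on each component, shows that $F$ is inessential.

Hence $F$ pulls the generator of $H^k_c(\R^k;\mathbb Z)$ back to zero. The transfer $H^k_c(\hat X;\mathbb Z)\to H^k(X;\mathbb Z)$ sends this pull-back to the image under $f^*$ of the generator of $H^k(N;\mathbb Z)$. So that image vanishes.

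The last assertion follows by applying this to the collapsing map $\mathbb T^n\#M\to\mathbb T^n$, which is non-zero on $H^n(\,\cdot\,;\mathbb Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dom}]
As in the previous proof, \eqref{eq:spectral} holds for some $\sigma>0$. Since $Z$ is empty, we can apply Proposition \ref{prop:smooth} with $K=O=X$, $\omega=0$, $P=\sigma$, $\gamma=1/n$ and $\theta=\sigma/2$. Then $\Sigma_r$ is closed and its conformal Laplacian is positive. So it admits a metric of positive scalar curvature.

The space $X$ is a compact absolute neighborhood retract. Therefore $\pi$ is within $o(1)$ of a continuous map $\pi'$ as $r\to0$. For small $r$, the map $\pi'\circ\Phi$ is close to the identity of $X$, and hence homotopic to it.
\end{proof}

\end{document}
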